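\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\db}{\overline\partial}
\newcommand{\pd}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\var}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title[Sharp H\"older estimates on domains with corners]
{Sharp H\"older estimates for $\db$ on piecewise $C^{1,1}$ strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct $\db$ homotopy operators on bounded Lipschitz domains cut out by finitely many strictly plurisubharmonic $C^{1,1}$ functions. For every real $r$, they solve $\db u=\var$ with $u\in\Lambda_{r+1/2}$ when $\var\in\Lambda_r$ is $\db$-closed. In particular, the $C^{1/2}$ estimate holds on transversal intersections of strictly pseudoconvex domains. The gain of $1/2$ can fail if the gradient of the defining function has any prescribed modulus of continuity weaker than Lipschitz. We also obtain solutions smooth up to the boundary on every bounded pseudoconvex Lipschitz domain.
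\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine the boundary smoothness needed for $\db$ solutions to gain half a derivative in H\"older spaces, and we show that the gain persists at corners. Let $n\geq2$. We call a bounded domain $D\subset\cc^n$ \emph{piecewise $C^{1,1}$ strictly pseudoconvex} if there are a neighborhood $U$ of $\pd D$ and real functions $\rho_1,\dots,\rho_m\in C^{1,1}(U)$ such that $D\cap U=\{\max_j\rho_j<0\}$ and, at each $p\in\pd D$,
\begin{itemize}
\item[(a)] if $\rho_j(p)=0$, then $\rho_j-c|z|^2$ is plurisubharmonic near $p$ for some $c>0$;
\item[(b)] some vector $\nu$ satisfies $d\rho_j(p)\nu>0$ for all $j$ with $\rho_j(p)=0$.
\end{itemize}
Condition (b) makes $\pd D$ Lipschitz. It holds if the faces meet transversally in the real sense. For $r\in\rr$, let $\Lambda_r(\ov D)$ be the space of restrictions to $D$ of the H\"older--Zygmund space $B^r_{\infty,\infty}(\cc^n)$. It equals $C^r(\ov D)$ for non-integer $r>0$.

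\begin{thm}\label{main}
Let $D$ be piecewise $C^{1,1}$ strictly pseudoconvex. There are linear operators $H_q$, defined on the $(0,q)$-forms in $\bigcup_r\Lambda_r(\ov D)$, with $H_{n+1}=0$ and
\[
\var=\db H_q\var+H_{q+1}\db\var,\qquad 1\leq q\leq n,
\]
such that the following hold for every $r\in\rr$.
\begin{itemize}
\item[(i)] $|H_q\var|_{\Lambda_{r+1/2}}\leq C_r\bigl(|\var|_{\Lambda_r}+|\db\var|_{\Lambda_{r-1/2}}\bigr)$.
\item[(ii)] $|H_q\var|_{\Lambda_\sigma}\leq C_{r,\sigma}|\var|_{\Lambda_r}$ for $\sigma<r+1/2$. If $m=1$, this also holds for $\sigma=r+1/2$.
\end{itemize}
\end{thm}

Since $L^\infty\subset\Lambda_0$ and $C^k\subset\Lambda_k$, we obtain the following.

\begin{cor}\label{cor}
Let $D$ be as above, for instance a transversal intersection of strictly pseudoconvex domains with $C^2$ boundary. Let $\var$ be a $\db$-closed $(0,q)$-form, $q\geq1$. Then $u=H_q\var$ solves $\db u=\var$. It belongs to $C^{1/2}(\ov D)$ if $\var$ is bounded, and to $C^{k+1/2}(\ov D)$ if $\var\in C^k(\ov D)$.
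\end{cor}

The class $C^{1,1}$ cannot be enlarged, even when there are no corners.

\begin{thm}\label{sharp}
Let $\omega\colon(0,\infty)\to(0,\infty)$ be nondecreasing, with $\omega(t)/t\to\infty$ as $t\to0$. There is a bounded domain $D=\{\rho<0\}\subset\cc^n$, with $d\rho\neq0$ on $\pd D$, such that near $\ov D$ the function $\rho$ is strictly plurisubharmonic and $|d\rho(x)-d\rho(y)|\leq C\omega(|x-y|)$, and with the following property. For all $r\geq0$ and $1\leq q<n$, there is a $\db$-closed $(0,q)$-form $\var\in\Lambda_r(\ov D)\cap C(\ov D)$ for which $\db u=\var$ has no solution in $\Lambda_{r+1/2}(\ov D)$. If $\omega(t)=t^\alpha$ with $0<\alpha<1$, we may replace $r+1/2$ by $r+1/2-(1-\alpha)/200$.
\end{thm}

We recall the earlier results, first for domains without corners. The $C^{1/2}$ estimate is due to Henkin--Romanov~\cite{RH} and Range--Siu~\cite{RS}, and an example of Stein shows that the exponent is optimal (see~\cite{Ke}). Siu~\cite{Si} and Lieb--Range~\cite{LR} estimated higher derivatives when the boundary is correspondingly smoother. Gong~\cite{Go} found that a $C^2$ boundary suffices for a homotopy operator $\Lambda_r\to\Lambda_{r+1/2}$ with $r>1$. Shi and Yao~\cite{SY1,SY2} reached $r>0$ and proved Sobolev estimates, including negative orders on smoother domains. Gong and Lanzani~\cite{GL} treated strongly $\cc$-linearly convex $C^{1,1}$ domains. The strongest result known to us is that of Yao~\cite{Ya}. It covers all real $r$ on $C^{1,1}$ domains that are locally biholomorphic to strongly $\cc$-linearly convex ones. It also contains $H^{s,p}$ estimates, which we do not consider.

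These results rest on holomorphic support functions, which need not exist under our hypotheses. For small $\e$, the function
\[
\RE z_2+|z|^2+2\sin(\e\log|z_1|)\RE z_1^2
\]
is strictly plurisubharmonic and $C^{1,1}$ in $\cc^2$. If it were nonnegative near $0$ on a complex curve $z_2=az_1^2+\cdots$, we would have both $|a+2|\leq1$ and $|a-2|\leq1$. Thus Theorem~\ref{main} goes beyond~\cite{Ya} already when $m=1$.

On transversal intersections, Range and Siu~\cite{RS} proved the $C^\beta$ estimate for $\beta<1/2$. The higher order estimates of Michel--Perotti~\cite{MP} and Peters~\cite{Pe} also miss the endpoint. The case $\beta=1/2$ is stated as an open problem in \cite{Go} and \cite{Ya}, and Corollary~\ref{cor} settles it.

Our proof uses the weighted formulae of Berndtsson--Andersson~\cite{BA}, in the formalism of Andersson~\cite{An}. We build one weight for each face by $L^2$ methods, so no support function is needed. At a corner, the absolute value of the kernel loses powers of a logarithm. To remove them we decompose the kernel dyadically around the complex tangent hyperplanes of all faces. Each piece can be integrated by parts with respect to any one of the faces, and the geometric mean of the resulting bounds is summable. The use of Stokes' theorem to avoid a logarithm has a precedent in Henkin's estimate for the bidisc~\cite{He}. Solving on shrinking neighborhoods of $\ov D$ and summing the solutions is an idea of Dufresnoy~\cite{Du}, and we globalize by Grauert's bumping method, as in~\cite{Ke}. Theorem~\ref{sharp} adapts the method of Sibony~\cite{Sib}, Forn\ae ss--Sibony~\cite{FS} and Berndtsson~\cite{Be}, in which bad weights in one variable produce bad Hartogs domains.

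The decomposition into scales is also useful without strict pseudoconvexity. Let $W^s$ denote the $L^2$ Sobolev space.

\begin{thm}\label{weak}
Let $D\subset\cc^n$ be a bounded pseudoconvex domain with Lipschitz boundary, and let $\var$ be a $\db$-closed $(0,q)$-form, $q\geq1$. If $\var\in W^s(D)$ with $s>0$, then $\db u=\var$ has a solution in $W^s(D)$. If $\var\in C^\infty(\ov D)$, it has a solution in $C^\infty(\ov D)$.
\end{thm}

For $C^\infty$ boundaries this is the theorem of Kohn~\cite{Ko}, whose weight $e^{-t|z|^2}$ we use. Harrington~\cite{Ha} obtained a range of $s$ limited by the smoothness of $\pd D$. Theorem~\ref{weak} answers Question~2 of~\cite{Go}, which concerns $C^2$ boundaries.

We have not been able to decide the following, which matters only for forms that are not $\db$-closed.

\medskip\noindent
{\bf Question.} \emph{When $m\geq2$, can the operators $H_q$ be chosen so that the term $|\db\var|_{\Lambda_{r-1/2}}$ may be omitted from Theorem~\ref{main}~(i)?}
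\medskip

Section~\ref{s2} constructs the weights, and section~\ref{s3} collects facts on $\Lambda_r$. The main estimate is in section~\ref{s4}. Theorems~\ref{main}, \ref{sharp} and \ref{weak} are proved in sections~\ref{s5}, \ref{s6} and \ref{s7}, respectively.

\section{The homotopy formula and the weights}\label{s2}

We write $\pd^a$ for the derivatives of order $a$, and $X\lesssim Y$ for $X\leq CY$. We will use H\"ormander's theorem~\cite{Ho1} in the following form. If $V$ is pseudoconvex, $\psi-c|z|^2$ is plurisubharmonic, and $f$ is a $\db$-closed $(0,q)$-form with $q\geq1$, then $\db v=f$ has a solution with
\[
\int_V|v|^2e^{-\psi}\leq C_nc^{-1}\int_V|f|^2e^{-\psi}.
\]

Put $w=\zeta-z$. We consider forms in $d\zeta,d\ov\zeta,d\ov z$, with $\db$ acting in both variables. A subscript $k$ denotes the component of degree $k$ in $d\zeta$. Let $\iota$ be contraction with $2\pi i\sum w_j\pd/\pd\zeta_j$. Then $\nabla=\iota-\db$ is an antiderivation and $\nabla^2=0$. Set
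\[
b=\frac{\sum\ov w_j\,d\zeta_j}{2\pi i|w|^2},\qquad \cB=\sum_{k=1}^nb\wedge(\db b)^{k-1}.
\]
The Bochner--Martinelli identity reads $\nabla\cB=1-[\Delta]$, where $[\Delta]$ is the part without $dz$ of the current of integration on the diagonal~\cite{An}.

By a \emph{weight} on a bounded open set $\Om$ we mean a smooth form $g=g_0+\dots+g_n$ on $\Om\times\Om$, holomorphic in $z$ and free of $d\ov z$, such that $g_k$ has type $(k,k)$ in $\zeta$, $\nabla g=0$, and $g_0(z,z)=1$. A product of weights is a weight. From $\nabla(g\wedge\cB)=g-[\Delta]$ we get $\db(g\wedge\cB)_n=[\Delta]-g_n$. For a smooth $(0,q)$-form $\var$ with compact support and $q\geq1$, we have $g_n\wedge\var=0$. Hence, with a sign depending on $q$,
\begin{equation}\label{kop}
\var=\db T\var+T\db\var,\qquad T\var(z)=\pm\int_{\zeta\in\Om}(g\wedge\cB)_n\wedge\var.
\end{equation}
Suppose that $g=O(\dist(\zeta,\pd\Om)^N)$ for all $N$, locally uniformly in $z$. Cutting off $\var$ near $\pd\Om$ then extends \eqref{kop} to all smooth $\var$ with $\var$ and $\db\var$ bounded.

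Let $K\geq1$. We call $\rho\colon\cc^n\to\rr$ \emph{$K$-admissible} if $\rho-|z|^2$ is plurisubharmonic and, with $\ell_\zeta(v)=2\sum\rho_{\zeta_j}(\zeta)v_j$,
\begin{equation}\label{adm}
|\rho(\zeta+v)-\rho(\zeta)-\RE\ell_\zeta(v)|\leq K|v|^2,\qquad|\ell_\zeta-\ell_z|\leq K|\zeta-z|.
\end{equation}
For $\zeta$ in $G=\{\rho<0\}$, define a Hermitian norm by
\[
\|v\|_\zeta^2=\frac{|\ell_\zeta(v)|^2}{\rho(\zeta)^2}+\frac{|v|^2}{|\rho(\zeta)|}.
\]
We use the same symbol for the induced norm of forms in $d\zeta,d\ov\zeta$.

\begin{prop}\label{weight}
If $\rho$ is $K$-admissible and $G$ is bounded, there is a weight $g$ on $G$ with
\[
\|g(z,\zeta)\|_\zeta\leq C(n,K,N)(1+\|w\|_\zeta)^{-N}\quad\text{for all }N.
\]
\end{prop}

\begin{proof}
Fix $a\in G$, and put $\e=|\rho(a)|$ and $G_a=\{\rho<\e\}$. By \eqref{adm} there is $c_0=c_0(K)>0$ such that $\|\zeta-a\|_a<c_0$ implies that $\zeta\in G$ and that $\|\cdot\|_\zeta$ and $\|\cdot\|_a$ are comparable.

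\emph{Peak functions.} Let $Z=(z-a)/\sqrt\e$, $t=\ell_a(z-a)/\e$, and
\[
\phi(Z)=\e^{-1}(\rho(z)-\rho(a))-\RE t-|Z|^2/2.
\]
Then $\phi-|Z|^2/2$ is plurisubharmonic, $\phi=O(|Z|^2)$, and $|\pd^2\phi|\lesssim1$. Take a cut-off function $\chi(Z)$ equal to $1$ near $0$, and solve $\db v=\db\chi$ in $\cc^n$ with the weight $2\phi+2n\log|Z|$. The function $h=\chi-v$ is entire, $h(0)=1$, and $\int|h|^2e^{-2\phi}(1+|Z|)^{-2n}\lesssim1$. On any unit ball, $\phi$ differs by $O(1)$ from the real part of a holomorphic affine function. The mean value inequality therefore gives $|h|\lesssim(1+|Z|)^ne^\phi$, and so
\[
|he^t|\lesssim(1+|Z|)^ne^{-|Z|^2/2}\quad\text{on }G_a.
\]
Take $\psi\in C_0^\infty((0,\frac1{4K}))$ with integral $1$, and let $\Psi(t)=\int\psi(\lambda)e^{\lambda t}\,d\lambda$. On $G_a$ we have $\RE t\leq2+K|Z|^2$, hence $|\Psi(t)|\leq C_N(1+|t|)^{-N}e^{|Z|^2/4}$. Thus $p_a=he^t\Psi(t)$ is entire and
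\begin{equation}\label{peak}
p_a(a)=1,\qquad|p_a(z)|\leq C_N(1+\|z-a\|_a)^{-N}\quad\text{on }G_a.
\end{equation}

\emph{Division.} Use linear coordinates in which $\|\cdot\|_a$ is Euclidean; this does not change $\iota$. By Cauchy's estimates there is a small $c>0$ such that $|p_a|\geq1/2$ on $B_a=\{\|\zeta-a\|_a<2c\}$, and such that $F=1-p_a(z)/p_a(\zeta)$ is $O(\min(1,|w|))$ on the pseudoconvex set $G_a\times B_a$. Skoda's division theorem~\cite{Sk}, for the $n$ generators $w_j$ and the parameter $\alpha=(n-\frac12)/(n-1)$, gives holomorphic functions $h_j$ on $G_a\times B_a$ with
\[
F=\sum h_jw_j,\qquad\int\sum|h_j|^2|w|^{1-2n}\leq C_n\int|F|^2|w|^{-2n-1}\lesssim1.
\]
If $z\in G$ and $c$ is small, \eqref{adm} shows that $G_a$ contains the ball with center $z$ and radius $c/(1+\|z-a\|_a)$. By the mean value inequality, the holomorphic form $Q_a=(2\pi i)^{-1}\sum h_j\,d\zeta_j$ satisfies
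\[
\iota Q_a=F,\qquad\|Q_a\|_a\lesssim(1+\|z-a\|_a)^{C_n}\quad\text{for }z\in G,\ \|\zeta-a\|_a<c.
\]

\emph{Patching.} The metric $\|\cdot\|_\zeta$ is slowly varying on $G$. By \cite[Thm.~1.4.10]{Ho2} there is a locally finite partition of unity $\{\chi_a\}$ on $G$, with bounded overlap, such that $\chi_a$ is supported in $\{\|\zeta-a\|_a<c\}$ and $\|d\chi_a\|_\zeta\lesssim1$. Put $Q=\sum\chi_a(\zeta)Q_a$ and
\[
g=(1-\nabla Q)^{n+1}=\Bigl(\sum\chi_a(\zeta)\frac{p_a(z)}{p_a(\zeta)}+\sum\db\chi_a\wedge Q_a\Bigr)^{n+1}.
\]
This is a weight. Every nonzero term of its binomial expansion contains the first sum as a factor. That sum decays rapidly in $\|w\|_\zeta$ by \eqref{peak}, while the second grows at most polynomially.
\end{proof}

\section{Preliminaries on H\"older--Zygmund spaces}\label{s3}

Let $D$ be a bounded open set and $d=\dist(\cdot,\pd D)$. For $s\in\rr$, let $\cS^s(D)$ be the Fr\'echet space of smooth forms in $D$ such that
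\[
\sup_Dd^{a-s}\sum_{b\leq a}|\pd^b\var|<\infty\quad\text{for all integers $a\geq0$ with $a>s$}.
\]
Restriction to an open subset and multiplication by a function in $C^\infty(\cc^n)$ are continuous on these spaces. So is $\db\colon\cS^s\to\cS^{s-1}$.

\begin{lemma}\label{HL}
Let $D$ be a bounded Lipschitz domain and $s\in\rr$. Then $\cS^s(D)\subset\Lambda_s(\ov D)$, and the forms in $\Lambda_s(\ov D)$ with harmonic coefficients belong to $\cS^s(D)$. Both inclusions are continuous.
\end{lemma}

\begin{proof}
Let $u\in\cS^s(D)$ and $a>s$. As $u$ grows at most like a power of $1/d$, it extends to a distribution by the Hahn--Banach theorem. A partition of unity reduces us to a domain above a Lipschitz graph. There, by \cite[Thm.~3.2]{Ry}, the $\Lambda_s$ norm is equivalent to $\sup_{k\geq0}2^{ks}\sup_D|\theta_k*u|$. Here $\theta_k\in C^\infty_0$, and for $k\geq1$ it is the $L^1$-normalized dilate by $2^{-k}$ of a fixed function whose moments of order less than $a$ vanish. The supports lie in a cone, so that for $z\in D$ the convex hull of $z-\operatorname{supp}\theta_k$ lies in $\{d\gtrsim2^{-k}\}$. Taylor's formula gives $|\theta_k*u|\lesssim2^{-ka}2^{-k(s-a)}$, as required.

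Now let $u\in\Lambda_s$ be harmonic, $a>s$ and $b\leq a$. Then $\pd^bu\in\Lambda_{s-a}$, and $\pd^bu(z)$ is the value of this distribution on a radial bump function with integral $1$ and radius $d(z)/2$. The bump function has norm $O(d(z)^{s-a})$ in the predual $B^{a-s}_{1,1}$.
\end{proof}

Let $P$ be convolution with the Bochner--Martinelli kernel. On compactly supported currents we have $\db P+P\db=I$, and $P$ gains one derivative locally in each $\Lambda_r$.

\begin{lemma}\label{harm}
Let $D$ be a bounded Lipschitz domain. There is a linear operator $H^0$ such that, for every $r\in\rr$, the maps
\[
H^0\colon\Lambda_r(\ov D)\to\Lambda_{r+1}(\ov D),\qquad R_0:=I-\db H^0-H^0\db\colon\Lambda_r(\ov D)\to\cS^r(D)
\]
are continuous.
\end{lemma}

\begin{proof}
Rychkov's extension operator $E$ is bounded from $\Lambda_r(\ov D)$ to $\Lambda_r(\cc^n)$ for all $r$ \cite[Thm.~4.1]{Ry}. We may assume that its values are supported in a fixed ball. Take $H^0=PE$. Then $R_0$ is bounded on $\Lambda_r$, and $R_0\var=P[\db,E]\var$ in $D$. This is the commutator used in \cite{Pe,Go}. It vanishes in $D$, so $R_0\var$ is harmonic there and Lemma~\ref{HL} applies.
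\end{proof}

Finally, let $\theta_t$ be the standard radial mollifier supported in $\{|z|\leq t\}$, and put $P_t=P(I-\theta_t*)$. By the mean value property, the kernel of $P_t$ is supported in $\{|z|\leq t\}$. By scaling, its $L^1$ norm is $O(t)$. We have the local identity
\begin{equation}\label{moll}
\db P_t+P_t\db=I-\theta_t*.
\end{equation}

\section{Estimates for the weighted operator}\label{s4}

Let $\rho_1,\dots,\rho_m$ be $K$-admissible with each $\{\rho_j<0\}$ bounded. Put $\rho=\max\rho_j$ and $\Om=\{\rho<0\}$. Assume that the diameter of $\Om$ and the functions $|\rho_j|,|d\rho_j|$ on $\Om$ are at most $K$. Let $g^j$ be the weight of Proposition~\ref{weight} for $\rho_j$, and define $T$ by \eqref{kop} with $g=g^1\wedge\dots\wedge g^m$.

\begin{prop}\label{key}
Let $0<\del\leq1$, $N\geq1$ and $M=N+n+3$. Let $\var$ be a smooth $(0,q)$-form in $\Om$, $q\geq1$, with
\[
|\var|\leq A(1+|\rho|/\del)^{-M},\qquad|\db\var|\leq A'(1+|\rho|/\del)^{-M}.
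\]
Then \eqref{kop} holds, and for $\rho(z)\leq-\del$
\[
|T\var(z)|\leq C\del^{1/2}\Bigl(\frac\del{|\rho(z)|}\Bigr)^N\min\bigl\{A+\del^{1/2}A',\ A\log^m(2/\del)\bigr\},
\]
where $C=C(n,m,K,N)$. If $|\rho_j(z)|\geq c$ for all but one $j$, the logarithm may be omitted, with $C$ depending also on $c$.
\end{prop}

\begin{proof}
We fix $z$, and let $\db$ and $\nabla$ act in $\zeta$ only. We still have $\nabla g^j=0$. Let $\ell_j$ be the linear form $\ell_z$ associated with $\rho_j$, and put
\[
\eta_j=|\rho_j(z)|,\qquad E_j=\eta_j+|\ell_j(w)|+|w|^2.
\]

\emph{Step 1. The size of the weights.} For the norm associated with $\rho_j$, \eqref{adm} gives
\[
|\rho_j(\zeta)|\lesssim E_j\lesssim|\rho_j(\zeta)|(1+\|w\|_\zeta)^2,\qquad
\|v\|_\zeta^2\lesssim\frac{E_j^2}{\rho_j(\zeta)^2}\Bigl(\frac{|\ell_j(v)|^2}{E_j^2}+\frac{|v|^2}{E_j}\Bigr).
\]
Thus, whenever $0<\e_j\leq2E_j$, Proposition~\ref{weight} expresses $g^j$ as a linear combination of wedge products of
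\begin{equation}\label{basis}
\alpha_j:=\ell_j(d\zeta)/\e_j,\qquad\ov\alpha_j,\qquad d\zeta_k/\sqrt{\e_j},\qquad d\ov\zeta_k/\sqrt{\e_j}.
\end{equation}
The products have type $(k,k)$ for various $k$, and their coefficients are $O((|\rho_j(\zeta)|/E_j)^M)$. Since $M$ can be taken arbitrarily large, $g$ vanishes to infinite order at $\pd\Om$. This proves \eqref{kop}, and it justifies the use of Stokes' theorem below. From now on $\rho(z)\leq-\del$, so that $\eta_j\geq\del$.

\emph{Step 2. Decomposition.} Let $\cB'$ be the coefficient in $\cB$ of one monomial of degree $q-1$ in $d\ov z$. We must estimate $\int g\wedge\cB'\wedge\var$. By a dyadic partition of unity, write $\cB'\wedge\var=\sum_rF_r$, where $r$ runs over powers of $2$ and $F_r$ is supported in $r/2\leq|w|\leq2r$. Each $F_r$ is a sum of $(k,k)$-forms. The coefficients of $\cB_k$ are homogeneous of degree $1-2k$ in $w$. Hence, in the basis of monomials in $e_k=d\zeta_k/r$ and $\ov e_k$,
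\begin{equation}\label{Fr}
F_r=O(r|\var|),\qquad\nabla F_r=O(r|\var|+r^2|\db\var|).
\end{equation}

Fix $\chi\in C_0^\infty(\{|t|<2\})$ with $0\leq\chi\leq1$ and $\chi=1$ on the unit disc in $\cc$. Put $\chi_j^\e=\chi(\ell_j(w)/\e)$ and $\tau_j=\ell_j(d\zeta)/(2\pi i\,\ell_j(w))$. Then $\nabla\tau_j=1$ where $\ell_j(w)\neq0$. For $\e\in\{\eta_j,2\eta_j,4\eta_j,\dots\}$ define
\begin{align*}
X_j^\e&=1-\nabla\bigl((1-\chi_j^\e)\tau_j\bigr)=\chi_j^\e-\db\chi_j^\e\wedge\tau_j&&\text{if }\e=\eta_j,\\
X_j^\e&=\nabla\sigma_j^\e,\qquad\sigma_j^\e=(\chi_j^\e-\chi_j^{\e/2})\tau_j&&\text{if }\e>\eta_j.
\end{align*}
(If $\ell_j=0$, these are $1$ and $0$, respectively.) The forms $X_j^\e$ are smooth and $\nabla$-closed. On $\Om$ they vanish for $\e>C$, and $\sum_\e X_j^\e=1$. With $\alpha_j$ as in \eqref{basis}, $X_j^{\e_j}$ is a bounded combination of $1$ and $\alpha_j\wedge\ov\alpha_j$, and $\sigma_j^{\e_j}$ is a bounded multiple of $\alpha_j$. On their supports, $|\ell_j(w)|\leq2\e_j$ and $\e_j\leq2E_j$. It remains to sum
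\[
\mathcal I(r,\e)=\int_\Om g\wedge X_1^{\e_1}\wedge\dots\wedge X_m^{\e_m}\wedge F_r
\]
over $r$ and $\e=(\e_1,\dots,\e_m)$.

\emph{Step 3. A direct bound.} Put $\e_*=\min\e_j\geq|\rho(z)|$, $\lambda=\max(1,r/\sqrt\del)$, and
\[
W=\Bigl(\frac\del{|\rho(z)|}\Bigr)^N\frac\del{\e_*}\,\lambda^{-4}.
\]
On the support of the integrand, $E_j\gtrsim\e_*+r^2$ for all $j$. Using an index $j$ with $\rho_j(\zeta)=\rho(\zeta)$, we get
\[
\Bigl(1+\frac{|\rho(\zeta)|}\del\Bigr)^{-M}\prod_j\Bigl(\frac{|\rho_j(\zeta)|}{E_j}\Bigr)^M\lesssim\Bigl(\frac\del{\e_*+r^2}\Bigr)^M\leq\lambda^{-2n}W.
\]
Each of the last two kinds of factors in \eqref{basis} is $e_k$ or $\ov e_k$ multiplied by $r/\sqrt{\e_j}\leq\lambda(\del/\e_j)^{1/2}$. A nonzero product contains at most $2n$ such factors. By type, a monomial of $g^j$ containing exactly one of $\alpha_j,\ov\alpha_j$ contains such a factor. Therefore the integrand is a sum of boundedly many $(n,n)$-forms
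\begin{equation}\label{term}
c(\zeta)\,\alpha_I\wedge\ov\alpha_J\wedge e_{I'}\wedge\ov e_{J'},\qquad|c|\lesssim rAW\prod_{j\in I\triangle J}(\del/\e_j)^{1/2}.
\end{equation}
Here $I,J\subset\{1,\dots,m\}$, and $\triangle$ is the symmetric difference. The terms are supported in
\[
\Pi=\{|w|\leq2r,\ |\ell_j(w)|\leq2\e_j\text{ for all }j\}.
\]

Let $v_I$ be the Euclidean length of $\bigwedge_{j\in I}(r\ell_j/\e_j)$, with $v_\emptyset=1$. We may assume $v_Iv_J\neq0$. Use $w/r$ as the variable. The monomial in \eqref{term} is then $O(v_Iv_J)$ times the volume form. Complete the forms $r\ell_j/\e_j$, $j\in I$, by an orthonormal basis of the orthogonal complement of their span. This gives a linear map with complex determinant of modulus $v_I$, and it sends $\Pi$ into a fixed polydisc. So $\Pi$ has volume $O(v_I^{-2})$, and likewise $O(v_J^{-2})$. Hence
\begin{equation}\label{vol}
\int_\Pi|\alpha_I\wedge\ov\alpha_J\wedge e_{I'}\wedge\ov e_{J'}|\lesssim\min(v_I/v_J,\ v_J/v_I)\leq1,
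\end{equation}
and consequently
\begin{equation}\label{direct}
|\mathcal I(r,\e)|\lesssim rAW.
\end{equation}
There are $O(\log^m(2/\del))$ values of $\e$, and
\begin{equation}\label{sumr}
\sum_rr\lambda^{-4}\lesssim\del^{1/2},\qquad\sum_rr^2\lambda^{-4}\lesssim\del.
\end{equation}
This proves the bound with the logarithm. If $\eta_j\geq c$ for all $j\neq i$, these $\e_j$ take boundedly many values and $\e_*\approx\e_i$. Then $\sum_\e\del/\e_*\lesssim1$, which proves the last assertion.

\emph{Step 4. Removal of the logarithm.} Fix $r$. We claim that there is a set $\mathcal K\subset(0,\infty)$, independent of $\e$ and with at most $m4^m+m+1$ elements, such that for \emph{every} $i$
\begin{equation}\label{claim}
|\mathcal I(r,\e)|\lesssim(rA+r^2A')W\gamma(\e_i),\qquad\gamma(t):=\sum_{\kappa\in\mathcal K}\min(t/\kappa,\kappa/t)^{1/2}.
\end{equation}
We put $\del,\eta_1,\dots,\eta_m$ into $\mathcal K$. When $\e_i=\eta_i$, the claim then follows from \eqref{direct}.

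Suppose that $\e_i>\eta_i$. The form $Y=g\wedge\bigwedge_{j\neq i}X_j^{\e_j}$ is even and $\nabla$-closed. The $(n,n)$-component of $\nabla(\sigma_i^{\e_i}\wedge Y\wedge F_r)$ is exact, so Stokes' theorem gives
\[
\mathcal I(r,\e)=\int_\Om\sigma_i^{\e_i}\wedge Y\wedge\nabla F_r.
\]
Expand this integrand as in Step~3, using \eqref{Fr}. We obtain terms of the form \eqref{term}, now with $i\in I$ and
\[
|c|\lesssim(rA+r^2A')W\prod_{j\in I\triangle J,\ j\neq i}(\del/\e_j)^{1/2}.
\]
If $i\in J$, then $\ov\alpha_i$ comes from a monomial of $g^i$. That monomial cannot contain $\alpha_i$, which is supplied by $\sigma_i^{\e_i}$. So $c$ has the additional factor $(\del/\e_i)^{1/2}\leq\gamma(\e_i)$, and \eqref{vol} gives the desired bound.

If $i\notin J$, then
\[
\frac{v_I}{v_J}=\frac\kappa{\e_i}\prod_{j\in I\setminus J,\ j\neq i}\frac\del{\e_j}\ \prod_{j\in J\setminus I}\frac{\e_j}\del,
\]
where $\kappa=\kappa(I,J,i)>0$ does not depend on $\e$. We put all these numbers $\kappa$ into $\mathcal K$. Set
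\[
x=|\log(v_I/v_J)|,\qquad y=\sum_{j\in I\triangle J,\ j\neq i}\log(\e_j/\del).
\]
Then $|\log(\kappa/\e_i)|\leq x+y$. By \eqref{vol}, the integral of the term is at most $C(rA+r^2A')W$ times
\[
e^{-x-y/2}\leq e^{-|\log(\kappa/\e_i)|/2}\leq\gamma(\e_i).
\]
This proves \eqref{claim}.

Taking the geometric mean of the $m$ inequalities \eqref{claim}, we get
\[
|\mathcal I(r,\e)|\lesssim(rA+r^2A')\Bigl(\frac\del{|\rho(z)|}\Bigr)^N\lambda^{-4}\prod_{i=1}^m\gamma(\e_i)^{1/m}.
\]
Each $\e_i$ runs over a geometric progression of ratio $2$. Hence $\sum_{\e_i}\gamma(\e_i)^{1/m}\leq C_m$, wherever the points of $\mathcal K$ lie. We sum in $\e$, and then in $r$ by \eqref{sumr}.
\end{proof}

\section{Construction of the homotopy operators}\label{s5}

\subsection{Star-shaped domains}
Let $\rho_0,\dots,\rho_m$ be $K$-admissible functions with bounded sublevel sets, where $\rho_0=L(|z|^2-R^2)$. Put $B=\{|z|<R\}$, $\rho=\max\rho_j$ and $\Om=\{\rho<0\}$. Assume that
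\begin{equation}\label{star}
\rho(tz)\leq t\rho(z)-8(1-t)\qquad\text{for }0\leq t\leq1,\ \rho(z)\leq2.
\end{equation}
Following rays from the origin to $\pd\Om$, we see that $|\rho|\approx\dist(\cdot,\pd\Om)$ in $\Om$.

\begin{prop}\label{local}
There is a linear operator $T$, given by a formula independent of $s$, such that $\var=\db T\var+T\db\var$ for $(0,q)$-forms $\var\in\cS^s(\Om)$, $q\geq1$. For $\chi\in C_0^\infty(B)$, the operator $\chi T$ is continuous
\begin{itemize}
\item[(i)] from $\{\var\in\cS^s\colon\db\var\in\cS^{s-1/2}\}$ to $\cS^{s+1/2}$;
\item[(ii)] from $\cS^s$ to $\cS^\sigma$ for $\sigma<s+1/2$, and for $\sigma=s+1/2$ if $m=1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\del_k=2^{-k}$ and $\Om_k=\{\rho<2\del_k\}$ for $k\geq0$. By \eqref{star},
\begin{equation}\label{depth}
-\rho(e^{-\tau}z)\gtrsim\del_k+|\rho(z)|\qquad\text{for }z\in\Om_k,\ \tau\geq\del_k.
\end{equation}
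Let $M_\tau$ be the pull-back by $z\mapsto e^{-\tau}z$. Take a rapidly decreasing function $\psi$ on $[1,\infty)$ with $\int\psi=1$ and $\int\lambda^j\psi(\lambda)\,d\lambda=0$ for all $j\geq1$ \cite[Ch.~VI, \S3.2]{St}. On $\Om_k$ define
\[
S_k\var=\int_1^\infty\psi(\lambda)M_{\lambda\del_k}\var\,d\lambda,\qquad\var_0=S_0\var,\qquad\var_k=S_k\var-S_{k-1}\var.
\]
These operations commute with $\db$, and $\sum\var_k=\var$ locally uniformly in $\Om$.

Let $\var\in\cS^s$ and let $l$ be a large integer. By \eqref{depth}, we have $|\pd_\tau^l\pd_z^aM_\tau\var|\lesssim(\del_k+|\rho|)^{s-a-l}$ on $\Om_k$ for $\tau\geq\del_k$. Expand in $\tau$ about $\del_k$. For $k\geq1$ the Taylor polynomial contributes nothing to $\var_k$, because of the moments of $\psi$. The remainder gives
\[
|\pd^a\var_k|\lesssim\del_k^l(\del_k+|\rho|)^{s-a-l}.
\]
This is immediate for $k=0$. Thus, for all $a$ and $M$,
\begin{equation}\label{LP}
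|\pd^a\var_k|\lesssim\del_k^{s-a}\bigl(1+|\rho-2\del_k|/\del_k\bigr)^{-M}\quad\text{on }\Om_k.
\end{equation}
The constant is controlled by finitely many seminorms of $\var$.

Let $T^k$ be the operator of Proposition~\ref{key} for the $m+1$ functions $\rho_j-2\del_k$. Its constants are uniform in $k$. Choose $c>0$ so that $\rho$ varies by at most $\del_k$ on each ball of radius $c\del_k$ centered in $\Om$. On $\Om$ set
\[
u_k=P_{c\del_k}\var_k+\theta_{c\del_k}*T^k\var_k,\qquad T\var=\sum_{k\geq0}u_k.
\]
By \eqref{kop} and \eqref{moll}, $\db u_k$ and the corresponding term of $T\db\var$ add up to $\var_k$.

Apply Proposition~\ref{key} with $A\approx\del_k^s$. In the term $P_{c\del_k}\var_k$ let derivatives fall on $\var_k$, and in the other term let them fall on the mollifier. For all $a$ and $N$ we obtain
\[
|\pd^au_k|\lesssim(k+1)^{m+1}\del_k^{s+1/2-a}(1+|\rho|/\del_k)^{-N}\quad\text{on }\Om.
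\]
The factor $(k+1)^{m+1}$ can be omitted if $\db\var\in\cS^{s-1/2}$, since \eqref{LP} for $\db\var$ then gives $A'\approx\del_k^{s-1/2}$. It can also be omitted near $\operatorname{supp}\chi$ if $m=1$, since $\rho_0$ is bounded away from $0$ there. Finally, if $a>\sigma$ and $N>a-\sigma$, then
\[
\sum_k\del_k^{\sigma-a}(1+|\rho|/\del_k)^{-N}\lesssim|\rho|^{\sigma-a}.
\]
So the series converges locally with all derivatives, and the assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $p\in\pd D$ and $J=\{j\colon\rho_j(p)=0\}$. Choose a unit vector $\nu$ and $\kappa>0$ with $d\rho_j(p)\nu\geq3\kappa$ for $j\in J$. For a small $h>0$, move the origin to $p-h\nu$ and let $B=\{|z|<2h\}$. On a neighborhood of $4\ov B$, the $\rho_j$ with $j\notin J$ are negative. Those with $j\in J$ are strictly plurisubharmonic there, and Taylor's formula at $p$ gives
\[
d\rho_j(z)z>\rho_j(z)+\kappa h.
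\]
These properties persist if we subtract from all the $\rho_j$ a smooth function with small $C^2$ norm. Integrating the derivative of $\rho_j(tz)/t$ yields $\rho_j(tz)\leq t\rho_j(z)-\kappa h(1-t)$ on $4B$. The function $\rho_0=|z|^2-4h^2$ satisfies an inequality of the same kind.

For $j\in J$, replace $\rho_j$ by its regularized maximum with $A(|z|^2-36h^2)$, where $A$ is large. The result is unchanged on $2B$, and it equals the quadratic function near $|z|=7h$, so it extends to $\cc^n$. After multiplication by a large constant, $\rho_0$ and these functions are admissible and satisfy \eqref{star}. Thus Proposition~\ref{local} applies to $D\cap B$, and also to the intersection of $B$ with each small perturbation of $D$ as above.

Choose such balls $B_1,\dots,B_l$ and open sets $V_\mu\Subset B_\mu$ covering $\pd D$. Take $\chi_\mu\in C_0^\infty(B_\mu)$ equal to $1$ near $\ov V_\mu$, and $0\leq\beta_\mu\in C_0^\infty(V_\mu)$ with $\sum\beta_\mu>0$ on $\pd D$. For a small $\eta>0$, put $D_0=D$ and
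\[
D_\mu=D\cup\{z\in U\colon\max\nolimits_j\rho_j(z)<\eta(\beta_1+\dots+\beta_\mu)(z)\},
\]
where the $\rho_j$ are the original defining functions. Let $T_\mu$ be the operator of Proposition~\ref{local} for $D_{\mu-1}\cap B_\mu$. For forms of positive degree on $D_{\mu-1}$, set
\[
R_\mu\var=\var-\db(\chi_\mu T_\mu\var)-\chi_\mu T_\mu\db\var=(1-\chi_\mu)\var-\db\chi_\mu\wedge T_\mu\var.
\]
This form vanishes near $\ov V_\mu$, and $D_\mu$ coincides with $D_{\mu-1}$ outside $V_\mu$. Extending by zero and using Proposition~\ref{local}~(ii), we get a continuous map $R_\mu\colon\cS^s(D_{\mu-1})\to\cS^s(D_\mu)$ for every $s$. It commutes with $\db$, as does the operator $R_0$ of Lemma~\ref{harm}.

The set $D_l$ contains $\ov D$. It is locally pseudoconvex, hence pseudoconvex. Take a smoothly bounded strictly pseudoconvex domain $G$ with $\ov D\subset G\Subset D_l$. By \cite{Go} there is a homotopy operator $T_*$ on $G$ that is continuous on $C^\infty(\ov G)$. In each degree $q\geq1$, define on $D$
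\[
H=H^0+\sum_{\mu=1}^l\chi_\mu T_\mu R_{\mu-1}\cdots R_0+T_*R_l\cdots R_0.
\]
The sum $\db H+H\db$ telescopes to the identity. The map $R_{\mu-1}\cdots R_0$ sends $\Lambda_r$ continuously to $\cS^r(D_{\mu-1})$ for every $r$, and it commutes with $\db$. The estimates therefore follow from Proposition~\ref{local} and Lemmas~\ref{HL} and~\ref{harm}.\qed

\section{Failure of the estimate below $C^{1,1}$}\label{s6}

We prove Theorem~\ref{sharp}. Let $\chi$ be as in section~\ref{s4}. For $Z\in\cc$ and $0<\e\leq1/2$, put
\[
p_\e(Z)=Z^4-\e^4,\qquad\psi_\e(Z)=\tfrac18\chi(Z/R)\log(|p_\e(Z)|^2+\e^{24}).
\]
The logarithm is subharmonic. On $R\leq|Z|\leq2R$, its derivatives of order $j\leq2$ are $O(R^{-j}\log R)$, uniformly in $\e$. Fix $R\geq2$ so large that $\Delta\psi_\e\geq-1$. The $C^2$ norm of $\psi_\e$ is $O(\e^{-24})$.

\emph{The domain.} For $\nu\geq1$, let $a_\nu=2^{-\nu}/n$ and
\[
h_\nu(t)=k_\nu^{-1}\psi_{\e_\nu}\bigl(\sqrt{k_\nu}\,(t-a_\nu)\bigr),\qquad t\in\cc.
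\]
We take $\e_\nu=4^{-\nu}$. If $\omega(t)=t^\alpha$, we take instead $\e_\nu=k_\nu^{-\gamma}$ with $\gamma=(1-\alpha)/100$. We have
\[
|dh_\nu(t)-dh_\nu(t')|\lesssim\e_\nu^{-24}\min(|t-t'|,k_\nu^{-1/2}).
\]
In either case we can therefore choose integers $k_\nu\geq2^{\nu^2}$ so large that $k_\nu^{-1/2}\leq\e_\nu\leq1/2$, that $2Rk_\nu^{-1/2}<a_\nu/4$, and that
\[
|h_\nu(t)|\leq|t|^2/2,\qquad|dh_\nu(t)-dh_\nu(t')|\leq2^{-\nu}\omega(|t-t'|).
\]
The supports of the $h_\nu$ are disjoint. So $h=\sum h_\nu$ satisfies $\Delta h\geq-1$ and $|h(t)|\leq|t|^2/2$, and $dh$ has modulus of continuity $\omega$. For $(z,w)\in\cc^{n-1}\times\cc$, define
\[
\phi(z)=\sum_{j<n}h(z_j),\qquad\rho=|w|^2e^{2\phi(z)}+|z|^2-1,\qquad D=\{\rho<0\}.
\]
Then $d\rho\neq0$ on $\pd D$, and $d\rho$ has modulus of continuity $C\omega$ on bounded sets. On $\{\rho<1/2\}$, the complex Hessian of $\rho$ is at least
\[
e^{2\phi}|dw+2w\,\pd\phi|^2+\bigl(1-\tfrac12|w|^2e^{2\phi}\bigr)|dz|^2\geq e^{2\phi}|dw+2w\,\pd\phi|^2+\tfrac14|dz|^2.
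\]
Thus $\rho$ is strictly plurisubharmonic there. We have $D=\{|z|<1,\ |w|<e^{-\Phi(z)}\}$, where $\Phi=\phi-\frac12\log(1-|z|^2)$.

\emph{The form.} Write $z=(x,y)\in\cc^q\times\cc^{n-1-q}$. Since $|h(t)|\leq|t|^2/2$, we have $\Phi(x,y)\geq\Phi(x,0)$. Fix $\nu$, drop it from $k_\nu$ and $\e_\nu$, and put $Z_j=\sqrt k\,(x_j-a_\nu)$. Let $L$ be a holomorphic affine function whose real part is the first order Taylor polynomial of $-\frac12\log(1-|x|^2)$ at $Z=0$. Then
\begin{equation}\label{Phi}
k\Phi(x,0)=k\RE L(x)+\sum_{j\leq q}\psi_\e(Z_j)+O(1)\qquad\text{for }\max|Z_j|\leq1.
\end{equation}
Take a nonzero radial function $0\leq\beta\in C_0^\infty(\{|t|<1/2\})$, and set
\[
f_\nu=w^ke^{kL(x)}\prod_{j\leq q}\e\beta(Z_j/\e)\ d\ov x_1\wedge\dots\wedge d\ov x_q.
\]
This form is $\db$-closed. On its support $e^{\psi_\e(Z_j)}\approx\e$. By \eqref{Phi} and $\sqrt k/\e\leq k$, we get $|\pd^af_\nu|\leq C_ak^a$ on $D$. By interpolation, $|f_\nu|_{\Lambda_r}\lesssim k^r$ for $r\geq0$. Hence $\var=\sum2^{-\nu}k_\nu^{-r}f_\nu$ is a $\db$-closed form in $\Lambda_r(\ov D)\cap C(\ov D)$.

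\emph{The obstruction.} Suppose that $\db u=\var$ with $u\in\Lambda_\sigma(\ov D)$ and $\sigma>0$. Let $\mathcal U$ be the unit disc with four tiny discs about the zeros of $p_\e$ removed. For $0<\lambda<1$ consider
\[
\Sigma=\{(x,0,w)\colon Z\in\mathcal U^q,\ |w|=\lambda e^{-\Phi(x,0)}\},\qquad
\Xi=\frac{e^{-kL(x)}\,dw\wedge dx_1\wedge\dots\wedge dx_q}{w^{k+1}\prod_{j\leq q}p_\e(Z_j)}.
\]
The chain $\Sigma$ is relatively compact in $D$, and $\Xi$ is a holomorphic form of top degree on $\{y=0\}$ near $\Sigma$. Mollifying $u$ and applying Stokes' theorem gives
\[
\int_\Sigma\var\wedge\Xi=\int_{\pd\Sigma}u\wedge\Xi.
\]
Only $f_\nu$ contributes on the left. By the mean value property, $\int\e\beta(Z/\e)p_\e(Z)^{-1}\,dA=-\e^{-1}\int\beta$. The left side therefore has modulus $c\,2^{-\nu}k^{-r}(k\e)^{-q}$, with $c>0$ independent of $\nu$.

On the right, integrate first in $\vartheta=\arg w$. On $\Sigma$ we have $dw=w(i\,d\vartheta-d\Phi)$, and $d\Phi$ is bounded uniformly in $\nu$. This integration produces Fourier coefficients of order $k$ or $k+1$ of the coefficients of $u$, and these are $O(k^{-\sigma})$. By \eqref{Phi}, the right side is at most a constant times
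\[
\lambda^{-k}k^{-\sigma}k^{1/2-q}\int_{\pd\mathcal U}\frac{e^{\psi_\e}}{|p_\e|}\,|dZ|\ \Bigl(\int_{\mathcal U}\frac{e^{\psi_\e}}{|p_\e|}\,dA\Bigr)^{q-1}.
\]
At each zero of $p_\e$ we have $e^{\psi_\e}=\e^3$ and $|p_\e'|=4\e^3$. So the first integral is $O(1)$ once the removed discs are small enough. The second is $O(1/\e)$, by scaling and the inequality $e^{\psi_\e}\leq|p_\e|^{1/4}+\e^3$ on the unit disc. Letting $\lambda\to1$, we conclude that
\[
2^{-\nu}\lesssim\e_\nu k_\nu^{r+1/2-\sigma}\quad\text{for all }\nu.
\]
This is false when $\e_\nu=4^{-\nu}$ and $\sigma=r+1/2$. It is also false when $\e_\nu=k_\nu^{-\gamma}$ and $\sigma=r+1/2-\gamma/2$, since $k_\nu\geq2^{\nu^2}$.\qed

\section{Boundary regularity on weakly pseudoconvex Lipschitz domains}\label{s7}

We prove Theorem~\ref{weak}. Fix an integer $N>s$ and a large parameter $t$. Put $\del_k=2^{-k}/t$ for $k\geq0$, and
\[
\|f\|_V^2=\int_V|f|^2e^{-t|z|^2},\qquad\|f\|_{V,k}=\sum_{a\leq N}\del_k^a\|\pd^af\|_V.
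\]
Define
\[
\mathcal N_s(f)=\inf\Bigl(\sum_{k\geq0}4^{ks}\|f_k\|_{D,k}^2\Bigr)^{1/2},
\]
where the infimum is over all decompositions $f=\sum f_k$ in $L^2(D)$. Since $D$ is Lipschitz, $W^s(D)=(L^2(D),W^N(D))_{s/N,2}$. The $J$-method of interpolation \cite[Ch.~3]{BL} then shows that, for each fixed $t$, $\mathcal N_s$ is an equivalent norm on $W^s(D)$. All constants below are independent of $t$. The reason is that $t\del_k\leq1$, so the weight changes by a bounded factor over distances $O(\del_k)$.

Cover $\ov D$ by finitely many balls $B$, each having an open convex cone $\Gamma$ such that $z+v\in D$ for $z\in D\cap3B$ and all sufficiently short $v\in\Gamma$, uniformly in $z$. Fix one such ball and a vector $\nu\in\Gamma$. The open set
\[
V_k=2B\cap(D-\del_k\nu)
\]
is pseudoconvex, and it contains the $2c\del_k$-neighborhood of $D\cap B$ for some $c>0$. Take $\psi\in C_0^\infty(\nu+\Gamma)$ with integral $1$ and with vanishing moments of orders $1,\dots,N-1$. On $V_k$ define
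\[
S_kf(z)=\int\psi(v)f(z+\del_kv)\,dv,\qquad G_0=S_0,\qquad G_k=S_k-S_{k-1}.
\]
For $z\in V_k$, the segments joining $z+\del_k\nu$ to the points at which $G_kf(z)$ evaluates $f$ lie in $D$. Let derivatives fall on the kernel. When $k>l$, also expand $f_l$ about $z+\del_k\nu$ to order $N-1$; the Taylor polynomial contributes nothing. Minkowski's inequality gives
\[
\|G_kf_l\|_{V_k,k}\lesssim\min(1,2^{(l-k)N})\|f_l\|_{D,l}.
\]
As $0<s<N$, Young's inequality for sequences yields
\begin{equation}\label{G}
\sum_k4^{ks}\|G_kf\|_{V_k,k}^2\lesssim\mathcal N_s(f)^2.
\end{equation}

Let $f$ be a $\db$-closed $(0,q)$-form in $W^s(D)$. Then $G_kf$ is $\db$-closed on $V_k$. By H\"ormander's theorem, the minimal solution of $\db v_k=G_kf$ satisfies $\|v_k\|_{V_k}\lesssim t^{-1/2}\|G_kf\|_{V_k}$. By \eqref{moll}, the form $u_k=P_{c\del_k}G_kf+\theta_{c\del_k}*v_k$ solves the same equation on $D\cap B$, and
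\[
\|u_k\|_{D\cap B,k}\lesssim(\del_k+t^{-1/2})\|G_kf\|_{V_k,k}.
\]
Thus $T_Bf=\sum u_k$ depends linearly on $f$ and solves $\db T_Bf=f$ on $D\cap B$. By \eqref{G}, for each $\chi\in C_0^\infty(B)$,
\[
\mathcal N_s(\chi T_Bf)\leq C_\chi t^{-1/2}\mathcal N_s(f).
\]

Choose $\chi_B\in C_0^\infty(B)$ with $\sum\chi_B=1$ near $\ov D$, and put
\[
S'f=\sum\chi_BT_Bf,\qquad Rf=\sum\db\chi_B\wedge T_Bf.
\]
Then $\db S'f=f+Rf$. Hence $R$ maps the Banach space of $\db$-closed forms in $W^s(D)$ into itself. For large $t$, its norm with respect to $\mathcal N_s$ is at most $1/2$. Therefore $S=S'(I+R)^{-1}$ is a solution operator bounded on $W^s$. The construction depends only on $N$ and $t$, so $S$ can be made bounded for two given exponents at once.

Finally, let $\var\in C^\infty(\ov D)$ be $\db$-closed, and take solutions $u_s\in W^s$ for $s=2,3,\dots$. Approximate the $\db$-closed form $v=u_{s+1}-u_s$ in $W^s$ by forms $v_j\in C^\infty(\ov D)$. Then $\db v_j\to0$ in $W^{s-1}$. If $S$ is bounded on both $W^{s-1}$ and $W^{s+1}$, the forms $v_j-S\db v_j$ are $\db$-closed, belong to $W^{s+1}$, and tend to $v$ in $W^{s-1}$. Subtracting one of them from $u_{s+1}$, we arrange inductively that $\|u_{s+1}-u_s\|_{W^{s-1}}\leq2^{-s}$. The limit of the $u_s$ solves $\db u=\var$ and lies in every $W^s(D)$, hence in $C^\infty(\ov D)$.\qed

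\end{document}
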